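\documentclass{llncs}
\usepackage{amsmath,amssymb}

\title{Fast approximation of the hyperbolicity of graphs:\\ a tight trade-off between time and accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every fixed $0<\epsilon\le 1/2$, the Gromov hyperbolicity of a graph with $n$ vertices and $m$ edges can be approximated within a factor $O(\log\frac1\epsilon)$ in $O(mn^{\epsilon})$ time. It can also be approximated within a factor $O(\log\log n)$ in $O(m\log^4 n)$ time. The algorithm is deterministic and combinatorial. Earlier constant-factor approximations take at least quadratic time, even on sparse graphs. We also prove that a factor $c\log\frac1\epsilon$ in $O(mn^\epsilon)$ time, for a small absolute constant $c>0$ and any sufficiently small $\epsilon$, would give a polynomial improvement over exhaustive search for triangle detection. Our trade-off is therefore optimal, up to the constant in the ratio, among combinatorial algorithms under the Boolean Matrix Multiplication Conjecture and among all algorithms under the Strong Triangle Conjecture. Under the latter conjecture, no constant factor is attainable in almost linear time.
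\end{abstract}

\section{Introduction}

The {\it hyperbolicity} $\delta(G)$ of a graph $G$, introduced by Gromov \cite{Gr}, measures how far the metric of $G$ is from the metric of a tree. It is small in many real-world networks, and it governs the error of a number of very fast algorithms. The diameter and the radius can be found in linear time with an additive error $O(\delta(G)+1)$ \cite{CDEHV}. Chepoi, Dragan, Habib, Vax\`es, and Al-Rasheed \cite{CDHVA} obtained the same guarantee for all eccentricities. They also approximated all distances in $\tilde O(n^2)$ time\footnote{The notation $\tilde O$ omits polylogarithmic factors. We write $\log$ for the binary logarithm.} when an estimate of $\delta(G)$ is supplied. To know how accurate such outputs are on a given network, one has to know $\delta(G)$ at least approximately. So far, this has been much more expensive than running the linear time algorithms themselves.

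Fournier, Ismail, and Vigneron \cite{FIV} showed how to obtain from the distance matrix the exact hyperbolicity in $O(n^{3.69})$ time, a 2-approximation in $O(n^{2.69})$ time, and a $2\log n$-approximation in $O(n^2)$ time. Duan \cite{Du} gave a $(2+\epsilon)$-approximation in $O(\epsilon^{-1}n^{2.38})$ time. Chalopin, Chepoi, Papasoglu, and Pecatte \cite{CCPP} reached a constant factor in $O(n^2)$ time from the distance matrix, and in $O(\min\{mn,n^{2.38}\})$ time from adjacency lists. The factor was lowered to 8, with an additive term 1, by Chalopin et al.\ \cite{CCDDMV}, who also showed that additively approximate distances suffice. All these methods examine every pair of vertices. To our knowledge, no constant-factor approximation in truly subquadratic time was known, even for $m=O(n)$. On the negative side, the reductions of \cite{BCH,FKMNNT} concern exact computation and do not exclude a large constant factor in linear time.

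In this paper, we determine how the approximation ratio depends on the running time as that time approaches linear. Our first main result (Theorem \ref{th:alg}) is a deterministic algorithm that, for any integer $2\le k\le\log n$, computes in $O(kmn^{1/k}\log^3n)$ time a number $\hat\delta$ with
$$\delta(G)\le\hat\delta\le O(\log k)\cdot\delta(G).$$
This gives a constant factor in $O(mn^\epsilon)$ time for every $\epsilon>0$, and a factor $O(\log\log n)$ in near-linear time.

The algorithm gives the edges weights that decay exponentially with the distance from a root. This deformation is due to Floyd \cite{Fl}, and its relation to hyperbolic geodesics was studied by Bonk, Heinonen, and Koskela \cite{BHK}. To the weighted graph we apply the deterministic version \cite{RTZ} of the Thorup--Zwick hierarchy \cite{TZ}, which has stretch $O(k)$. We then {\it count the edges} of the paths it finds. If $G$ is $D$-hyperbolic, all relevant paths have $O(D\log k)$ edges. Conversely, if they are that short, they prove that $G$ is $O(D\log k)$-hyperbolic.

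Our second main result (Theorem \ref{th:lower}) shows that the logarithmic dependence is the right one, unless triangles can be detected faster. Exhaustive search finds a triangle in a graph of maximum degree $\Delta$ in $O(n\Delta^2)$ time. For arbitrarily large constants $t$, we reduce this problem to approximating within a factor $\Omega(t)$ the hyperbolicity of one sparse graph of size $\tilde O(n\Delta^{2-\eta})$, where $\eta=2^{-O(t)}$. Two conjectures then become relevant.

\medskip
{\em The Boolean Matrix Multiplication (BMM) Conjecture} (see \cite{VW}): No combinatorial algorithm, even a randomized one, multiplies two Boolean $n\times n$ matrices, or equivalently detects a triangle in an $n$-vertex graph, in $O(n^{3-\gamma})$ time for some $\gamma>0$.

\medskip
{\em The Strong Triangle Conjecture} \cite{ABKZ}: No algorithm, even a randomized one, detects a triangle in an $n$-vertex graph of maximum degree $O(\sqrt n)$ in $O(n^{2-\gamma})$ time for some $\gamma>0$.

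\medskip
As usual, ``combinatorial'' informally excludes methods such as fast matrix multiplication. The 3SUM and APSP hypotheses were recently refuted \cite{AV}, and refutations of SETH and related conjectures have been announced (see \cite{Ch}). We use none of those, and we know of no refutation of the two conjectures above. The reduction itself is unconditional.

The closest earlier technique is the short cycle removal of Abboud, Bringmann, Khoury, and Zamir \cite{ABKZ}, which gives hardness for distance oracles of any constant stretch. Our reduction also passes through graphs of large girth. However, it does not preserve a triangle: it unrolls the triangle into a long path, and then provides shortcuts for every short path that does not wind around a triangle.

The constants in our bounds are large, and we have not tried to optimize them.

\section{Preliminaries}

\subsection{Heights and ancestors}
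Graphs are finite, undirected, and simple. The graph $G=(V,E)$ whose hyperbolicity is sought is connected, unweighted, and given by adjacency lists. Its distance function is $d=d_G$, and a {\it geodesic} is a shortest path. The {\it girth} of a graph is the minimum length of a cycle. Running times refer to the word RAM with words of $O(\log n)$ bits.

We fix a root $s$ and a $BFS(s)$-tree $T$, by which we mean any shortest path tree rooted at $s$. The {\it height} of a vertex $x$ is $h(x)=d(s,x)$. For $0\le i\le h(x)$, we denote by $x_i$ the ancestor of $x$ in $T$ of height $i$. The height $h(e)$ of an edge is the smaller of the heights of its ends.

\subsection{Gromov products and hyperbolicity}
Let $(x|y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$. The graph $G$ is {\it $\delta$-hyperbolic} if
$$(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$$
for all vertices $w,x,y,z$, and $\delta(G)$ is the least such $\delta$. If the inequality holds for $w=s$ and all $x,y,z$, then $\delta(G)\le2\delta$ \cite{BrHa,Gr}. The number $2\delta(G)$ is an integer. It is zero exactly when every block of $G$ is a clique \cite{Ho}, which can be tested in linear time. To {\it approximate the hyperbolicity within a factor $\rho$} is to output $\hat\delta$ with $\delta(G)\le\hat\delta\le\rho\,\delta(G)$.

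We abbreviate $(x|y)_s$ to $(x|y)$. By the triangle inequality, $(x|y)\ge h(x)-d(x,y)$, and every vertex of an $(x,y)$-geodesic has height at least $(x|y)$. Moreover,
\begin{equation}\label{eq:thin}
d(x_i,y_i)\le4\delta(G)\qquad\mbox{for all integers }0\le i\le(x|y).
\end{equation}
Indeed, $(x_i|x)=(y|y_i)=i$, and so $(x_i|y_i)\ge i-2\delta(G)$.

The next inequality is the standard tool for constructing visual metrics (see \cite[Chapter III.H]{BrHa}).

\begin{proposition}\label{prop:chain}
Let $c>0$ and let $\beta:V\times V\to\mathbb R$ satisfy $\beta(x,z)\ge\min\{\beta(x,y),\beta(y,z)\}-c$ for all $x,y,z$. Then, for any vertices $p_0,\dots,p_N$ with $N\ge1$,
$$2^{-\beta(p_0,p_N)/(2c)}\le2\sum_{a=1}^N2^{-\beta(p_{a-1},p_a)/(2c)}.$$
\end{proposition}

\begin{proof}
We use induction on $N$, the case $N=1$ being trivial. Let $f=2^{-\beta/(2c)}$ and let $S$ be the sum on the right. Choose $a$ so that the terms before the $a$th one add up to at most $S/2$, and so do the terms after it. Then $f\le S$ on each of the pairs $(p_0,p_{a-1})$, $(p_{a-1},p_a)$, $(p_a,p_N)$, where the first pair is omitted if $a=1$ and the last if $a=N$. At most two applications of the hypothesis give $f(p_0,p_N)\le2S$. \qed
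\end{proof}

\section{Fast approximation of hyperbolicity}\label{sec:alg}
We first give a local condition that bounds the hyperbolicity. We then show how to certify this condition without inspecting all the pairs of vertices it involves.

\subsection{A local criterion}
Let $R$ be a positive even integer. For $j\ge1$, call $x,y$ a {\it $j$-pair} if
$$d(x,y)\le R\qquad\mbox{and}\qquad(j+1)R\le\min\{h(x),h(y)\}<(j+2)R.$$
The tree $T$ is {\it $R$-contracting} if $d(x_{jR},y_{jR})\le R/2$ for every $j\ge1$ and every $j$-pair $x,y$. This condition is a relative of the dismantlability of \cite{CCPP} and of the rooted insize of \cite{CCDDMV}. The proof below uses a variant of the separation level of \cite{CDHVA}.

\begin{proposition}\label{prop:local}
If $T$ is $R$-contracting, then $\delta(G)\le45R$.
\end{proposition}

\begin{proof}
Let $\sigma(x,y)$ be the largest integer $j\ge0$ with $jR\le\min\{h(x),h(y)\}$ and $d(x_{jR},y_{jR})\le R/2$. If two vertices of height $jR>0$ are within distance $R$, their ancestors of height $(j-1)R$ are within distance $R/2$. Hence $d(x_{jR},y_{jR})\le R/2$ for all $0\le j\le\sigma(x,y)$, and
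\begin{equation}\label{eq:s1}
\sigma(x,z)\ge\min\{\sigma(x,y),\sigma(y,z)\}-1.
\end{equation}
The definitions also give
\begin{align}
\sigma(x,y)&\ge\lfloor\min\{h(x),h(y)\}/R\rfloor-1\quad\mbox{if }d(x,y)\le R,\label{eq:s2}\\
d(x,y)&\le h(x)+h(y)-2R\sigma(x,y)+R/2.\label{eq:s3}
\end{align}
By (\ref{eq:s3}), $(x|y)\ge R\sigma(x,y)-R/4$. We claim that $(x|y)\le R\sigma(x,y)+21R$.

Let $v$ be a vertex of minimum height on an $(x,y)$-geodesic, and let $j=\lfloor h(v)/R\rfloor$. We show that $\sigma(v,x)\ge j-19$. This is clear if $v=x$. Otherwise, cut the geodesic between $v$ and $x$ at vertices $v=p_0,\dots,p_N=x$ into pieces of length $R$, except that the first piece may be shorter. By (\ref{eq:s2}), $\sigma(p_{a-1},p_a)\ge j-1$ for $1\le a\le N$. Repeated halving and (\ref{eq:s1}) give $\sigma(v,p_a)\ge j-1-\lceil\log a\rceil$. As $d(v,p_a)\ge(a-1)R$ and $h(v)<(j+1)R$, inequality (\ref{eq:s3}) yields
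$$h(p_a)/R\ge j+a-2\log a-7.$$
Since $h(p_{a-1})\ge h(p_a)-R$, a second use of (\ref{eq:s2}) gives $\sigma(p_{a-1},p_a)\ge j+a-2\log a-10$. By Proposition \ref{prop:chain} with $\beta=\sigma$ and $c=1$,
$$2^{-\sigma(v,x)/2}\le2\cdot2^{-(j-10)/2}\sum_{a\ge1}a2^{-a/2}<18\cdot2^{-(j-10)/2}<2^{-(j-19)/2}.$$
Thus $\sigma(v,x)\ge j-19$, and similarly $\sigma(v,y)\ge j-19$. So $\sigma(x,y)\ge j-20$, and the claim follows from $(x|y)\le h(v)<(j+1)R$.

Combining the two estimates of the Gromov product with (\ref{eq:s1}), we get $(x|z)\ge\min\{(x|y),(y|z)\}-22.25R$ for all $x,y,z$. Hence $\delta(G)\le44.5R$. \qed
\end{proof}

\subsection{Lightest paths in weighted slabs}
Fix integers $k\ge2$ and $D\ge1$, where $D$ is a guess for the hyperbolicity. Set
$$\lambda=\lceil\log(10k)\rceil,\qquad L=512D,\qquad\kappa=520\lambda,\qquad R=\kappa L.$$
Note that $R=O(D\log k)$. For $j\ge1$, the {\it slab} $F_j$ is the subgraph of $G$ induced by the vertices with heights in $[(j-1)R,(j+3)R]$. An edge $e$ of $F_j$ gets the weight
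$$w_j(e)=2^{-\lfloor(h(e)-jR)/L\rfloor}.$$
A {\it lightest path} is a path of minimum weight in $F_j$ between its ends, and $d_j$ denotes the weighted distance in $F_j$. Let $S_j$ be the set of vertices of height $jR$. Our first observation holds in every graph.

\begin{proposition}\label{prop:close}
If $x,y$ is a $j$-pair, then $d_j(x_{jR},y_{jR})\le5L$.
\end{proposition}

\begin{proof}
Go from $x_{jR}$ to $x$ in $T$, then to $y$ along a geodesic, and then to $y_{jR}$ in $T$. The heights on the geodesic lie between $jR+R/2$ and $(j+3)R$, so the whole walk lies in $F_j$. Each tree path weighs at most $L(1+\frac12+\frac14+\cdots)=2L$. The geodesic weighs at most $R2^{-\kappa/2}=\kappa2^{-\kappa/2}L\le L$. \qed
\end{proof}

The next proposition turns a multiplicative loss $k$ in the weights into a loss $\log k$ in the number of edges.

\begin{proposition}\label{prop:short}
Suppose that $\delta(G)\le D$. Then every lightest path of weight at most $5kL$ between two vertices of $S_j$ has at most $R/4$ edges.
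\end{proposition}

\begin{proof}
Let $P$ be such a path, let $i_0$ be its minimum height, and let $U=jR-i_0$. If $U\ge L$, then $P$ contains an edge of each of the heights $i_0,\dots,i_0+L-1$. Each of these weighs at least $2^{U/L-1}$, whence $2^{U/L}\le10k$. So $U\le\lambda L$ in all cases. The main step is the following assertion.

\medskip\noindent
$(*)$ {\it Let $i_0\le i\le jR$, and let $Q$ be a subpath of $P$ whose vertices all have height at least $i$ and whose ends $u,v$ have height at most $i+8D$. Then $Q$ has fewer than $L$ edges.}
\medskip

Suppose that $Q$ has at least $L$ edges. Rescale the weights to $\omega(e)=2^{(i-jR)/L}w_j(e)$. Then $\omega(e)\le w_j(e)$ and
$$2^{-(h(e)-i)/L}\le\omega(e)\le2\cdot2^{-(h(e)-i)/L}.$$
The first $L$ edges of $Q$ have height at most $i+2L$, so $L/4\le\omega(Q)\le5kL$. Therefore $X:=8\omega(Q)/D$ satisfies $2^{10}\le X\le2^{11+\lambda}$.

Cut $Q$ at vertices $u=p_0,\dots,p_N=v$ into pieces $Q_1,\dots,Q_N$, each having between $D$ and $2D$ edges. Put $b_a=h(p_{a-1})-i\ge0$. The first $D$ edges of $Q_a$ show that $\omega(Q_a)\ge\frac D2\,2^{-b_a/L}$. Also, $(p_{a-1}|p_a)-i\ge b_a-2D$. Hence
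$$2^{-((p_{a-1}|p_a)-i)/(2D)}\le2\cdot2^{-b_a/(2D)}\le2\cdot2^{-b_a/L}\le4\omega(Q_a)/D.$$
Proposition \ref{prop:chain}, with $\beta=(\cdot|\cdot)-i$ and $c=D$, now gives $i-(u|v)\le2D\log X$. Consequently,
$$d(u,v)=h(u)+h(v)-2(u|v)\le4D(4+\log X)\le\lambda L.$$
So a $(u,v)$-geodesic $Q'$ stays at heights within $2\lambda L$ of $jR$, and thus lies in $F_j$. Its vertices have height at least $(u|v)$, so each of its edges satisfies $\omega(e)\le2X^{2D/L}=2X^{1/256}$. It follows that
$$\omega(Q')\le8D(4+\log X)X^{1/256}<DX/8=\omega(Q).$$
The strict inequality says that $X^{255/256}/(4+\log X)>64$. This is true at $X=2^{10}$, and the left-hand side increases for $X\ge 2^{10}$. Replacing $Q$ by $Q'$ gives a walk lighter than $P$, a contradiction. This proves $(*)$.

Now follow $P$ from a vertex $u^0$ of height $i_0$ to one of its ends $y$. As long as $u^a\ne y$, let $u^{a+1}$ be the last vertex of this part of $P$ having height at most $i_0+8D(a+1)$. If $u^a\ne y$, then $h(u^a)=i_0+8Da\le jR$ and no later vertex has smaller height. So $(*)$ applies to the subpath from $u^a$ to $u^{a+1}$, and there are at most $U/(8D)+1\le64\lambda+1$ such subpaths. Counting both ends, $P$ has at most $2L(64\lambda+1)\le130\lambda L=R/4$ edges. \qed
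\end{proof}

\subsection{The algorithm}
Let $b=\lceil2n^{1/k}(1+\ln n)\rceil$, and let $|F_j|$ be the number of vertices and edges of $F_j$. We use two standard subroutines, as in \cite{RTZ}.

\subsubsection{Nearest sources.}
Given $A\subseteq S_j$, let $N_A(v)$ list the $b$ vertices of $A$ nearest to $v$ with respect to $d_j$, with ties broken by a fixed order of $A$. If fewer than $b$ vertices of $A$ are reachable from $v$, the list contains all of them. Otherwise it is called {\it full}. If $c\in N_A(v)$, then $c\in N_A(u)$ for every $u$ on a lightest $(c,v)$-path. Hence all lists can be found by running Dijkstra's algorithm simultaneously from all of $A$, with each vertex accepting and forwarding only its first $b$ distinct sources. This takes $O(b|F_j|\log n)$ time. With each $c\in N_A(v)$ we store $d_j(c,v)$ and the number $len(c,v)$ of edges of the lightest path found.

\subsubsection{Hitting sets.}
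For a family of at most $n$ subsets of $A$, each of size $b$, the greedy algorithm finds a subset of $A$ of size at most $(1+\ln n)|A|/b$ that meets all of them. For the full lists of the vertices of $S_j$, this also takes $O(b|F_j|\log n)$ time.

\medskip
The procedure {\sc Test}$(D)$ is as follows.

\medskip\noindent
(01)\hspace*{0.5cm}{\bf for} each $j\ge1$ with $(j+1)R\le\max_vh(v)$\\
(02)\hspace*{1cm}build $F_j$ and set $A_0:=S_j$\\
(03)\hspace*{1cm}{\bf for} $i=0$ to $k-1$\\
(04)\hspace*{1.5cm}compute the lists $N_{A_i}(x)$, $x\in S_j$\\
(05)\hspace*{1.5cm}{\bf for} each $x\in S_j$ and $c\in N_{A_i}(x)$ with $d_j(c,x)\le5kL$\\
(06)\hspace*{2cm}{\bf if} $len(c,x)>R/4$ {\bf then} reject\\
(07)\hspace*{1.5cm}let $A_{i+1}\subseteq A_i$ be a greedy hitting set of the full lists from (04)\\
(08)\hspace*{0.5cm}accept

\begin{proposition}\label{prop:test}
For every graph $G$ and every integer $D\ge1$, the following hold.
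\begin{enumerate}
\item[$(a)$] If $\delta(G)\le D$, then {\sc Test}$(D)$ accepts.
\item[$(b)$] If {\sc Test}$(D)$ accepts, then $\delta(G)\le45R$.
\item[$(c)$] For $k\le\log n$, {\sc Test}$(D)$ runs in $O(kmn^{1/k}\log^2n)$ time.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This is Proposition \ref{prop:short}.

(b) Let $x,y$ be a $j$-pair, and put $u=x_{jR}$ and $v=y_{jR}$. By Proposition \ref{prop:close}, $d_j(u,v)\le5L$. Since $|A_{i+1}|\le|A_i|/(2n^{1/k})$, the set $A_k$ is empty. Let $i$ be the largest index for which some $c\in A_i$ satisfies $\min\{d_j(c,u),d_j(c,v)\}\le5iL$. Such an index exists because $u\in A_0$, and $i\le k-1$. Both $d_j(c,u)$ and $d_j(c,v)$ are at most $5(i+1)L\le5kL$.

Suppose that $c\notin N_{A_i}(u)$. Then this list is full and all its members are within weighted distance $5(i+1)L$ of $u$. One of them belongs to $A_{i+1}$, contrary to the choice of $i$. So $c\in N_{A_i}(u)$, and likewise $c\in N_{A_i}(v)$. As line (06) did not reject,
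$$d(u,v)\le len(c,u)+len(c,v)\le R/2.$$
Thus $T$ is $R$-contracting, and Proposition \ref{prop:local} applies.

(c) Every vertex and every edge belongs to at most five slabs, so the total time is $O(kbm\log n)$. After multiplication by $2^{3\kappa}$, all weights are integers not exceeding $2^{4\kappa}=k^{O(1)}$. Hence each weighted distance occupies $O(1)$ words. \qed
\end{proof}

If every block of $G$ is a clique, we output $0$. Otherwise $\delta(G)\ge\frac12$. We then run {\sc Test}$(D)$ for $D=1,2,4,\dots$ until it accepts, and output $\hat\delta=45R$. By part (a), this takes $O(\log n)$ tests and the last guess satisfies $D\le2\delta(G)$. By part (b), $\delta(G)\le\hat\delta=O(D\log k)$. This proves our first main result. Its two special cases use $k=\min\{\lceil2/\epsilon\rceil,\lfloor\log n\rfloor\}$ and $k=\lfloor\log n\rfloor$.

\begin{theorem}\label{th:alg}
There is a deterministic algorithm that, given a graph $G$ and an integer $2\le k\le\log n$, approximates $\delta(G)$ within a factor $O(\log k)$ in $O(kmn^{1/k}\log^3n)$ time. In particular, $\delta(G)$ can be approximated
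\begin{enumerate}
\item[$(a)$] within a factor $O(\log\frac1\epsilon)$ in $O(mn^\epsilon)$ time, for every fixed $0<\epsilon\le\frac12$;
\item[$(b)$] within a factor $O(\log\log n)$ in $O(m\log^4n)$ time.
\end{enumerate}
\end{theorem}

By \cite[Proposition 1 and Theorem 2]{CDHVA}, one can compute in linear time upper estimates of all eccentricities with error at most $24\delta(G)+1$. Theorem \ref{th:alg} makes this error bound explicit.

\begin{corollary}
For every fixed $0<\epsilon\le\frac12$, given only the graph $G$, one can compute in $O(mn^\epsilon)$ total time, for every vertex, an interval of length $O(\delta(G)\log\frac1\epsilon+1)$ that contains its eccentricity.
\end{corollary}

\section{Conditional lower bounds on approximation}\label{sec:lower}
In this section, $\Gamma$ is an instance of triangle detection with $n$ vertices and maximum degree at most $\Delta$, where $1\le\Delta\le n$. Fix a multiple $t\ge24$ of $4$ and set
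$$r=3\cdot2^t,\qquad g=2(r^2+r),\qquad\theta=1+\tfrac{2r}3(2g+3)(g+1).$$
Then $4\theta\le80r^5\le2^{6t}$. Hidden constants and exponents of logarithms may depend on $t$. We transform $\Gamma$ successively into graphs $H$, $K$, and $G$, of which only the last needs to be connected.

\subsection{Unrolling triangles}
Let $q\ge2$ be the least power of two with $q^\theta\ge12\Delta$. Put $p=q^{2g+3}$, $M=p^{g+1}$, and $Z=[M]$, where $[M]=\{1,\dots,M\}$. Let $N=qM^{2r/3}=q^\theta$, so that $12\Delta\le N=O(\Delta)$. The elements of $[q]$ are called {\it letters}. In this subsection, a subscript on a vector denotes a coordinate.

For every prime power $p$ and every odd $a\ge3$, Lazebnik and Ustimenko \cite{LU} explicitly construct a $p$-regular bipartite graph with $p^a$ vertices on each side and girth at least $a+5$. Let $\Lambda$ be this graph for $a=g+1$, and identify each side with $Z$. By K\H onig's theorem, $\Lambda$ splits into $p$ perfect matchings. We regard them as permutations $\pi_{c,\alpha}$ of $Z$, indexed by $c\in[p/q]$ and $\alpha\in[q]$.

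We define graphs $B_j$ and colorings $\chi_j:Z^j\to[p/q]$ by induction on $j$. The vertices of $B_j$ are the pairs $(i,x)$ with $0\le i\le j$ and $x\in Z^j$, and $i$ is the {\it layer} of $(i,x)$. For $1\le i\le j$ and each letter $\alpha$, an edge with letter $\alpha$ joins $(i-1,x)$ to $(i,x')$, where $x'$ is obtained from $x$ by replacing $x_i$ with
$$\pi_{\chi_{i-1}(x_1,\dots,x_{i-1}),\,\alpha}(x_i).$$
The edges with a given letter form a perfect matching between two consecutive layers. So $B_j$ has maximum degree at most $2q$, and its balls of radius $g$ have fewer than $(2q)^{g+1}\le p/q$ vertices. We can therefore choose $\chi_j$ greedily so that $\chi_j(x)\ne\chi_j(y)$ whenever $(j,x)$ and $(j,y)$ are distinct and within distance $g$ in $B_j$. Let $B=B_{2r}$. The permutations, the colorings $\chi_0,\dots,\chi_{2r-1}$, and $B$ can be computed in $\tilde O(qM^{2r})=\tilde O(N^3/q^2)$ time.

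\begin{proposition}\label{prop:girth}
Each $B_j$ has girth greater than $g$.
\end{proposition}

\begin{proof}
The graph $B_0$ is a single vertex. For $j\ge1$, the layers $0,\dots,j-1$ of $B_j$ form $M$ disjoint copies of $B_{j-1}$, indexed by the last coordinate. Call the other edges {\it new}. By induction, a cycle $C$ of length at most $g$ must contain new edges.

Send $(i,x)$ to the vertex $x_j$ on the left side of $\Lambda$ if $i<j$, and on the right side if $i=j$. This map collapses each copy of $B_{j-1}$ to one vertex. It sends a new edge with letter $\alpha$ into the matching indexed by $(\chi_{j-1}(x_1,\dots,x_{j-1}),\alpha)$.

Consider two new edges that are consecutive among the new edges of $C$. If they share an end, their letters differ. Otherwise they are joined by a path with distinct ends in one copy of $B_{j-1}$, and then their values of $\chi_{j-1}$ differ. In both cases their images are different edges of $\Lambda$. Thus $C$ maps to a nontrivial closed walk of length at most $g$ without backtracking, which contradicts the girth of $\Lambda$. \qed
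\end{proof}

\begin{proposition}\label{prop:unroll}
A randomized algorithm constructs, in $\tilde O(n\Delta^{2-1/\theta})$ time, a graph $H$ of girth greater than $r^2+r$ and a homomorphism $\psi:H\to\Gamma$ with the following property. For each triangle $a_0a_1a_2$ of $\Gamma$, with probability at least $\frac12$, the graph $H$ has a path $\Pi$ with $r$ edges whose vertices are mapped, in order, to $a_0,a_1,a_2,a_0,a_1,\dots$
\end{proposition}

\begin{proof}
Give each vertex $a$ of $\Gamma$ an independent uniformly random {\it name} from $[q]\times Z^{2r/3}$. There are $N$ names. The name of $a$ consists of a letter $\alpha(a)$ and $2r/3$ {\it entries}. Obtain $\Gamma'$ from $\Gamma$ by deleting every edge $ab$ such that, in $\Gamma$, the vertex $a$ has another neighbor with the name of $b$, or $b$ has another neighbor with the name of $a$. In $\Gamma'$, the neighbors of any vertex have distinct names. A given triangle survives with probability at least $1-6\Delta/N\ge\frac12$.

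For $1\le j\le r$, say that the coordinate $2j-1$ is {\it owned} by the residue $j$ modulo $3$, and the coordinate $2j$ by the residue $j-1$. Each residue $c$ owns $2r/3$ coordinates, which we match in order with the entries of a name. A vertex $(i,x)$ of $B$ {\it agrees} with $(a,c)$ if, for every coordinate $l$ owned by $c$ and the corresponding entry $\zeta$ of the name of $a$,
$$x_l=\begin{cases}\pi_{\chi_{l-1}(x_1,\dots,x_{l-1}),\,\alpha(a)}(\zeta)&\mbox{if }l\le i,\\ \zeta&\mbox{if }l>i.\end{cases}$$
In that case $(i,x)$, $c$, and the letter $\alpha(a)$ determine the whole name of $a$.

The graph $H$ has an edge for each tuple $(j,a,b,w)$, where $1\le j\le r$, $(a,b)$ is an ordered pair of adjacent vertices of $\Gamma'$, and $w$ is a vertex in layer $2j-1$ of $B$ that agrees with both $(a,j-1)$ and $(b,j)$. The ends of this edge are $(w^-,a)$ and $(w^+,b)$. Here $w^-$ is the neighbor of $w$ in layer $2j-2$ along the letter $\alpha(b)$, and $w^+$ is its neighbor in layer $2j$ along the letter $\alpha(a)$. The vertices of $H$ are the ends of these edges, and $\psi$ is the projection to the second component.

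{\it Size.} Given $j,a,b$, choose the coordinates of $w$ from left to right. Those owned by $j-1$ or $j$ are forced, and the other $2r/3$ are free. So there are $M^{2r/3}=N/q=O(\Delta^{1-1/\theta})$ choices, and they can be listed directly. Thus $H$ has $O(n\Delta^{2-1/\theta})$ edges. Since $N=O(\Delta)$ and $\Delta\le n$, the construction of $B$ also fits into the stated time.

{\it Girth.} Associate with the edge $(j,a,b,w)$ the path $w^-ww^+$ of $B$. Suppose that two edges of $H$ at the same vertex $(v,a)$ have the same middle vertex $w$, and let their other ends be mapped by $\psi$ to $b$ and $b'$. Both $\alpha(b)$ and $\alpha(b')$ equal the letter of the edge $vw$. Also, $w$ agrees with $(b,c)$ and $(b',c)$ for the same residue $c$. So the neighbors $b,b'$ of $a$ in $\Gamma'$ have the same name. Hence $b=b'$ and the two edges coincide. It follows that a cycle of length $l$ in $H$ (a pair of parallel edges included) gives a closed walk of length $2l$ in $B$ without backtracking. By Proposition \ref{prop:girth}, $l>g/2=r^2+r$.

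{\it The path $\Pi$.} Suppose that the triangle $a_0a_1a_2$ survives, and read its indices modulo $3$. Let $z\in Z^{2r}$ have the entries of the name of $a_c$ in the coordinates owned by $c$, for each $c$. Walk through the layers of $B$, from $w_0=(0,z)$ to $w_1,\dots,w_{2r}$, using at step $l$ the letter $\alpha(a_c)$, where $c$ owns $l$. Coordinate $l$ changes only at step $l$. Hence every $w_i$ agrees with $(a_c,c)$ for all three residues $c$. The walk enters $w_{2j-1}$ along the letter $\alpha(a_j)$ and leaves it along the letter $\alpha(a_{j-1})$. Therefore the vertices $(w_{2j},a_j)$, $0\le j\le r$, form the required path. \qed
\end{proof}

\subsection{Shortcuts}
The next step is a form of color-coding \cite{AYZ}. Identify the vertices of $\Gamma$ with distinct binary strings of length $\lceil\log n\rceil$. A {\it pattern} $\iota=(\mu,J)$ consists of a map $\mu:V(\Gamma)\to\{0,1\}^r$ that reads $r$ fixed positions (repetitions allowed) and a triangle-free graph $J$ on $\{0,1\}^r$. There are $O(\log^rn)$ patterns. Let $H_\iota$ be the spanning subgraph of $H$ formed by the edges that $\mu\circ\psi$ maps to edges of $J$.

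The graph $K$ consists of a set of {\it base vertices}, identified with $V(H)$, and of disjoint copies of all the graphs $H_\iota$. Each base vertex is joined to its copy in each $H_\iota$ by a new path with $r$ edges, called a {\it connector}. There are no other edges.

\begin{proposition}\label{prop:gap}
The graph $K$ has the following properties.
\begin{enumerate}
\item[$(a)$] If $\Gamma$ is triangle-free and $d_H(u,v)\le r$, then $d_K(u,v)\le3r$.
\item[$(b)$] If $u,v$ are the ends of a path $\Pi$ as in Proposition \ref{prop:unroll}, then $d_K(u,v)\ge r^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The image under $\psi$ of a shortest $(u,v)$-path is a triangle-free graph with at most $r+1$ vertices. Some $r$ positions distinguish all these vertices: as long as two of them are not distinguished, one more position increases the number of distinct projections. Let $\mu$ read these positions, and let the edges of $J$ be the images of the edges of the path. The path then lies in $H_{(\mu,J)}$, and two connectors complete it to a path of length at most $3r$.

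(b) Suppose that $K$ has a $(u,v)$-path of length less than $r^2$. Its base vertices cut it into fewer than $r/2$ parts, each consisting of two connectors and a path in some $H_\iota$. View the latter paths in $H$. Together with $\Pi$ they form a connected subgraph with fewer than $r^2+r$ edges, which is a tree by the girth of $H$. Consequently, they cover all $r$ edges of $\Pi$, and each of them meets $\Pi$ in a subpath or not at all. So some $H_\iota$ contains three consecutive edges of $\Pi$. But $\psi$ maps these edges onto a triangle, which $\mu$ cannot map into the triangle-free graph $J$. \qed
\end{proof}

\subsection{From distances to hyperbolicity}
We finally stack rescaled copies of $K$, in the spirit of the combinatorial horoballs of Groves and Manning \cite{GM}. Using subdivisions in place of graph powers keeps the stack sparse. From now on, let $\ell=4r^2$ and $R=4\ell=16r^2$.

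For $0\le i\le t$, let $K_i$ be obtained from $K$ by subdividing each edge into $2^i$ edges. Let $H'$ be obtained from $H$ by subdividing each edge into $32r$ edges. The {\it sheets} are the disjoint graphs $\{s\},K_0,K_1,\dots,K_t,H'$, in this order. Orient the edges of $K$ and $H$ arbitrarily. Each vertex of a sheet other than $\{s\}$ has a {\it predecessor} in the previous sheet:
\begin{itemize}
\item[(1)] The predecessor of a vertex of $K_0$ is $s$.
\item[(2)] For $i\ge1$, the vertex of $K_i$ at position $a\in\{0,\dots,2^i\}$ on an edge of $K$ has as predecessor the vertex of $K_{i-1}$ at position $\lfloor a/2\rfloor$ on that edge.
\item[(3)] In $H'$, the predecessor of a vertex of $H$ is the corresponding base vertex of $K_t$. A subdivision vertex has the same predecessor as the tail of its edge.
\end{itemize}
The graph $G$ is the union of the sheets and of new {\it vertical paths} of length $\ell$, one from each sheet vertex other than $s$ to its predecessor. The vertical paths form a $BFS(s)$-tree $T$. The sheet $K_i$ lies at height $(i+1)\ell$, and $H'$ at height $(t+2)\ell$.

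We regard the vertices of $K_i$ also as points of the metric graph of $K$, in which each edge is a segment of length one. For $i'<i$, a vertex of $K_i$ and its ancestor in $K_{i'}$ are then points at distance at most $2^{-i'}$.

\begin{proposition}\label{prop:reduction}
The graph $G$ is constructed in $\tilde O(n\Delta^{2-1/\theta})$ time and satisfies $|E(G)|\le4|V(G)|$. Moreover:
\begin{enumerate}
\item[$(a)$] If $\Gamma$ is triangle-free, then $\delta(G)\le45R$.
\item[$(b)$] If $\Gamma$ has a triangle, then $\delta(G)\ge tR/32$ with probability at least $\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
The size of $G$ exceeds that of $H$ by a factor $O(\log^rn)$, which gives the time bound. Each subdivided sheet has at most twice as many edges as vertices, $K_0$ has at most $|V(K_1)|$ edges, and all other edges belong to $T$. This gives the bound on $|E(G)|$.

(a) By Proposition \ref{prop:local}, it suffices to show that $T$ is $R$-contracting. Let $x,y$ be a $j$-pair and $P$ an $(x,y)$-geodesic. The vertices of height $jR$ form the sheet $K_{i'}$ with $i'=4j-1$. All heights on $P$ are at least $jR+2\ell$. So $P$ can meet only the sheets $H'$ and $K_i$ with $i\ge i'+2$.

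Call a maximal nontrivial subpath of $P$ inside a sheet a {\it segment}. Consecutive segments are separated by at least one whole vertical path. As $P$ has at most $4\ell$ edges, there are at most four segments. Outside the segments, the ancestor in $K_{i'}$ does not change along $P$.

For a segment with $a$ edges in $K_i$, the ancestors of its ends in $K_{i'}$ are at distance at most
$$2^{i'}(a2^{-i}+2\cdot2^{-i'})\le a/4+2\le a/4+R/16.$$
For a segment in $H'$, the predecessors $u,v$ of its ends are base vertices with $d_H(u,v)\le R/(32r)+2\le r$. By Proposition \ref{prop:gap}(a), their copies in $K_{i'}$ are at distance at most $3r2^t=R/16$. Summing over the segments gives $d(x_{jR},y_{jR})\le R/4+4\cdot R/16=R/2$.

(b) With probability at least $\frac12$, the graph $H$ has a path $\Pi$ as in Proposition \ref{prop:unroll}. Its ends $u,v$, viewed in $H'$, satisfy $d(u,v)\le32r^2=8\ell$. Hence $(u|v)\ge(t-2)\ell\ge(t/2+1)\ell$. Let $u',v'$ be their ancestors in $K_{t/2}$, which are the copies of the base vertices $u,v$. By (\ref{eq:thin}), $d(u',v')\le4\delta(G)$.

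Suppose that $d(u',v')<t\ell/2$. Every vertex of a $(u',v')$-geodesic is then at distance less than $t\ell/4$ from one of its ends. So the geodesic consists of edges of sheets $K_i$ with $t/4<i<3t/4$ and of whole vertical paths between such sheets. Each of these edges and vertical paths joins two points of the metric graph of $K$ at distance at most $2^{-t/4}$. Since $t\ge24$, we get
$$d_K(u,v)\le2^{-t/4}\,t\ell/2=2t\,2^{-t/4}r^2<r^2,$$
contrary to Proposition \ref{prop:gap}(b). Therefore $\delta(G)\ge t\ell/8=tR/32$. \qed
\end{proof}

An approximation within any factor smaller than $t/1440$ distinguishes the two cases of Proposition \ref{prop:reduction}, and repetition reduces the error probability. Given $0<\epsilon\le2^{-144}$, let $t$ be the largest multiple of $4$ with $2^{6t}\le1/\epsilon$. Then $t\ge24$, $t\ge\frac1{12}\log\frac1\epsilon$, and $1/\theta\ge4\epsilon$. This proves our second main result, with $c=1/20000$.

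\begin{theorem}\label{th:lower}
There are constants $c,\epsilon_0>0$ such that the following holds for every fixed $0<\epsilon\le\epsilon_0$. Suppose that the hyperbolicity of graphs $G=(V,E)$ with $|E|\le4|V|$ can be approximated within a factor $c\log\frac1\epsilon$ in $O(|V|^{1+\epsilon})$ time. Then a randomized algorithm detects triangles in $n$-vertex graphs of maximum degree $\Delta$ in $\tilde O((n\Delta^{2-4\epsilon})^{1+\epsilon})$ time. Apart from its calls to the approximation algorithm, this algorithm is combinatorial.
\end{theorem}

For $\Delta=n$ this running time is $O(n^{3-\epsilon})$, and for $\Delta=O(\sqrt n)$ it is $\tilde O(n^{2-2\epsilon^2})$. Combining these bounds with Theorem \ref{th:alg}, we obtain the trade-off.

\begin{corollary}\label{cor:tight}
Under the Strong Triangle Conjecture, the best factor within which the hyperbolicity can be approximated in $O(mn^\epsilon)$ time is $\Theta(\log\frac1\epsilon)$ as $\epsilon\to0$. In particular, no constant factor is attainable in $m^{1+o(1)}$ time. Both statements hold for combinatorial algorithms under the BMM Conjecture.
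\end{corollary}

The exclusion of a constant factor needs less than the Strong Triangle Conjecture. By Proposition \ref{prop:reduction}, a constant factor in $m^{1+o(1)}$ time would give a single $\eta>0$ such that triangles can be detected in $n^{1+o(1)}\Delta^{2-\eta}$ time for all $\Delta$, including arbitrarily small powers of $n$. Our reduction treats $t$ as a constant, so it leaves open whether $O(\log\log n)$ is the best factor in $\tilde O(m)$ time.

\end{document}
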